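\documentclass[a4paper,11pt]{article}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Definition}[Theorem]{Definition}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Example}[Theorem]{Example}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fh}{\mathfrak h}
\newcommand{\fp}{\mathfrak p}
\newcommand{\fl}{\mathfrak l}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\Exp}{\operatorname{Exp}}

\begin{document}

\title{Dense representations of 4-manifold groups\\ and of Kleinian groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
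\maketitle

\begin{abstract}
For a closed oriented 4-manifold with $\chi<|\sigma|$, the index of the
anti-self-duality operator predicts large families of flat connections.
We prove that they exist, even when the manifold is only topological: the
fundamental group has representations with dense image in every $\SU(n)$ and
$\SO(n)$, in families of at least the predicted dimension. Both the inequality and the
dimension are optimal. We also prove that every torsion-free, non-elementary convex cocompact
Kleinian group of infinite covolume deforms to Zariski dense convex cocompact subgroups of
$\SO(n,1)$ and $\SU(n,1)$, for every $n\geq 3$.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $M$ be a closed, connected and oriented topological 4-manifold, with Euler
characteristic $\chi(M)$ and signature $\sigma(M)$. For a compact Lie group $G$,
the variety of representations $\hom(\pi_1(M),G)$ is a compact real algebraic set.
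We bound its size from below in terms of the integer
$$
d(M)=1+\frac{|\sigma(M)|-\chi(M)}2=b_1(M)-\min\{b^+(M),b^-(M)\}.
$$

When $M$ is smooth, a connection on the trivial $G$-bundle is flat if and only if it is
anti-self-dual, for either orientation. With the more favorable orientation, the
index formula of \cite{AHS} assigns to $\hom(\pi_1(M),G)$ the expected dimension
$d(M)\dim G$. This count does not produce any representation. Flat connections
do not move with the metric, so a generic metric does not make them transverse, and real
equations may have far fewer solutions than their number suggests. A priori all representations could be abelian. The problem we solve is whether the predicted representations exist.

\begin{Theorem}
\label{Theorem:dense}
Let $M$ be a closed, connected and oriented topological 4-manifold with
$$
\chi(M)<|\sigma(M)|.
$$
Let $G=\SU(n)$ with $n\geq 2$, or $G=\SO(n)$ with $n\geq 3$.
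Every neighborhood of the trivial representation in $\hom(\pi_1(M),G)$
contains a manifold of dimension at least $d(M)\dim G$ that consists of representations
with dense image in $G$.
\end{Theorem}

The hypothesis is equivalent to $d(M)\geq 2$. The theorem is optimal for every value
of $(\chi,\sigma)$: if $\chi\geq|\sigma|$ the fundamental group may be cyclic, and if
$\chi<|\sigma|$ it may be free of rank $d(M)$ (Example~\ref{Example:optimal}).
The bound on the dimension, without density, holds for all compact semisimple groups.

\begin{Theorem}
\label{Theorem:dimension}
Let $M$ be a closed, connected and oriented topological 4-manifold and let $G$ be a
compact connected semisimple Lie group. The local dimension of $\hom(\pi_1(M),G)$ at the
trivial representation is at least $d(M)\dim G$. In particular
$$
\chi(M)-|\sigma(M)|\ \geq\ 2-2\,\frac{\dim\hom(\pi_1(M),G)}{\dim G}.
$$
\end{Theorem}

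For a definite intersection form we obtain more (Corollary~\ref{Corollary:definite}). In this case
the trivial representation is a smooth point of $\hom(\pi_1(M),G)$ for every Lie group $G$,
and $\pi_1(M)$ has the Malcev completion of a free group.

\medskip

The restrictions that $\pi_1(M)$ imposes on $\chi(M)$ and on $\chi(M)-|\sigma(M)|$ have been
studied since the work of Hausmann and Weinberger \cite{HW} and of Kotschick
\cite{Kotschick}; see also Gromov \cite[\S 8]{Gromov} and Eckmann \cite{Eckmann} for
the comparison with the deficiency and with $\ell^2$-Betti numbers. The usual arguments are linear,
as they apply the signature theorem with twisted coefficients. When $\chi(M)<|\sigma(M)|$ they
show that the first $\ell^2$-Betti number is positive and, combined with a criterion of
Howie \cite{Howie}, that a subgroup of finite index maps onto a non-abelian free group.
This does not give Theorem~\ref{Theorem:dense}, because a representation induced from a proper
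subgroup is never dense. On the nonlinear side, Gerstenhaber and Rothaus \cite{GR} construct
representations in compact groups for 2-complexes with $b_2=0$, and Fr\o yshov \cite{Froyshov}
treats $b_2=1$ for $\SO(3)$, assuming that the cup product is nonzero.
In Theorem~\ref{Theorem:dense} the second Betti number of $\pi_1(M)$ may be arbitrarily large,
and its deficiency arbitrarily negative. We know of no earlier proof that the expected
dimension is attained, even for smooth manifolds.

\medskip

The deformation argument has a second application, to hyperbolic 3-manifolds. A
Kleinian group $\Gamma<\SO_0(3,1)$ can be viewed in a larger group $G$, where it is contained in a proper algebraic
subgroup, and one asks whether a small deformation is Zariski dense. For surface groups of
large genus the corresponding question was answered by Kim and Pansu \cite{KimPansu}. In dimension
three, deformations are known to exist when one can bend along a totally geodesic surface
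\cite{JohnsonMillson}, or under a cohomological hypothesis, infinitesimal rigidity relative to
the boundary. With this hypothesis, the variety of characters in $\SL_4(\R)$ is described by Ballas,
Danciger and Lee \cite{BDL} in finite volume and by Porti \cite{Porti} in infinite volume.
The next theorem needs neither assumption.

\begin{Theorem}
\label{Theorem:Kleinian}
Let $\Gamma<\SO_0(3,1)$ be torsion-free, non-elementary, convex cocompact and not cocompact.
Let $G$ be one of
$$
\SO_0(p,q),\qquad \SU(p,q),\qquad \SL_{p+q}(\R),\qquad\text{with } p\geq 3,\ q\geq 1 .
$$
Every neighborhood of the standard inclusion in $\hom(\Gamma,G)$ contains a manifold of
dimension at least $(1-\chi(\Gamma))\dim G$ that consists of discrete, faithful and Zariski
dense representations. For $G=\SO_0(p,1)$ and $G=\SU(p,1)$ they can be taken convex cocompact.
\end{Theorem}

Cocompact groups have to be excluded, since some of them are locally rigid in $\SO(4,1)$
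\cite{Kapovich94,Scannell}.

\medskip

We outline the proof of Theorem~\ref{Theorem:dense}, assuming $b^+\geq b^-$. It has two steps.
The first one reduces the number of equations. At the trivial representation, the first obstruction to
integrating $x\in H^1(M,\R)\otimes\fg$ is $[x\cup x]\in H^2(M,\R)\otimes\fg$.
By the Jacobi identity this class is isotropic for the tensor product of the intersection form and an
invariant inner product on $\fg$. So it vanishes as soon as its component in a maximal negative subspace does.
We prove the same statement for the full nonlinear equations, on any finite complex with the
homotopy type of $M$. As a result, near the trivial representation $\hom(\pi_1(M),G)$
is the zero set of an equivariant map $\fg^m\to\fg^{m-d}$, with $d=d(M)$.

The second step solves these equations over the reals. We move through the chain
$$
\SO(2)\subset\SO(3)\subset\cdots\subset\SO(n)\subset\SU(n).
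$$
Each group is fixed by an involution of the next one, and this involution acts as $-1$ on the directions
of a slice that leave the smaller group. The unit spheres in those directions form a tower of sphere
bundles, all of whose points generate dense subgroups. A Borsuk--Ulam argument on the tower provides solutions.

Keeping half of an obstruction space with a quadratic form is the
finite dimensional counterpart of anti-self-duality; it is used by Borisov and Joyce \cite{BJ}
for sheaves on Calabi--Yau fourfolds. Interpolating a lattice gauge field in order to apply Chern--Weil
theory goes back to L\"uscher \cite{Luscher}. The sign action on the slice at a representation in $\SL_n(\R)\subset\SL_{n+1}(\R)$ appears in
\cite{Porti}, and our Euler class computation is of the kind introduced by Fadell and Husseini \cite{FH}.

The method needs such a chain of subgroups. We do not know whether Theorem~\ref{Theorem:dense} holds for all
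symplectic and exceptional groups, nor whether Theorem~\ref{Theorem:Kleinian} holds for $\mathrm{Sp}(p,1)$.

\paragraph{Organization of the paper}
Section~\ref{Section:prelim} collects background on representations, Lie groups and equivariant maps.
Section~\ref{Section:deform} contains the deformation theorem on which both applications rest.
In Section~\ref{Section:4mfd} we reduce the number of equations for a 4-manifold group, prove
Theorems~\ref{Theorem:dense} and~\ref{Theorem:dimension}, and give examples.
Theorem~\ref{Theorem:Kleinian} is proved in Section~\ref{Section:Kleinian}.

\section{Preliminaries on varieties of representations}
\label{Section:prelim}

\subsection{Representations and cochains}
\label{Section:cochains}

Let $K$ be a finite connected simplicial complex with ordered vertices, and let $G$ be a Lie group with Lie
algebra $\fg$. For a cochain $a\in C^1(K,\fg)$ we use the conventions $a_{ji}=-a_{ij}$ and $a_{ii}=0$, and we set
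$g_{ij}=\exp(a_{ij})$. When $a$ is small, its \emph{curvature} $F(a)\in C^2(K,\fg)$ is
\begin{equation}
\label{eqn:F}
F(a)_{ijk}=\log(g_{ij}\,g_{jk}\,g_{ki}),\qquad i<j<k .
\end{equation}
By the Baker--Campbell--Hausdorff formula, $F$ is analytic, depends only on $\fg$, commutes with
homomorphisms of Lie algebras, and satisfies
$$
F(a)=\delta a+O(|a|^2).
$$

Choose a maximal tree $T\subset K$ and let $m$ be the number of edges outside $T$. Those edges
generate $\pi_1(K)$, and the triangles give a complete set of relations. We identify the space of cochains that vanish on
$T$ with $\fg^m$. Then the exponential map identifies the small zeros of $F$ in $\fg^m$ with a
neighborhood of the trivial representation in $\hom(\pi_1(K),G)\subset G^m$.

Any real 1-cochain differs by a unique coboundary from one that vanishes on $T$. Writing $B^2=\delta C^1(K,\R)$, we get an exact sequence
\begin{equation}
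\label{eqn:exact}
0\to H^1(K,\R)\to \R^m\overset\delta\to B^2\to 0 .
\end{equation}

\subsection{Dense subgroups and rigid subalgebras}

Near the identity, density can be read in the Lie algebra. The following result goes back to Kuranishi
\cite{Kuranishi}; see \cite[Theorem~2.1]{BG}.

\begin{Theorem}[\cite{Kuranishi,BG}]
\label{Theorem:Kuranishi}
A connected semisimple Lie group $G$ has a neighborhood $\Omega$ of the identity with the following property.
If $g_1,\ldots,g_m\in\Omega$ and their logarithms generate $\fg$ as a Lie algebra, then
$g_1,\ldots,g_m$ generate a dense subgroup of $G$.
\end{Theorem}

We also need a special case of Richardson's rigidity theorem \cite{Richardson}, whose short proof we include.

\begin{Lemma}[\cite{Richardson}]
\label{Lemma:rigid}
Let $\fg=\fh\oplus\fp$, with $\fh$ a subalgebra and $[\fh,\fp]\subset\fp$. Assume that $H^1(\fh,\fp)=0$.
If $\fl_k$ is a sequence of subalgebras that converges to $\fh$ in the Grassmannian, then for $k$ large
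$\fl_k=\Ad(e^{p_k})\fh$, with $p_k\in\fp$ and $p_k\to0$.
\end{Lemma}

\begin{proof}
A subspace close to $\fh$ is the graph of a small linear map $f\colon\fh\to\fp$. Choose a complement $C$ of
$B^1(\fh,\fp)=Z^1(\fh,\fp)$ in the space of those maps. To first order, conjugation by $e^{p}$ changes $f$ by the
coboundary of $\pm p$. By the implicit function theorem there exist $p_k\to 0$ such that $\Ad(e^{-p_k})\fl_k$ is the
graph of some $f_k\in C$, with $f_k\to0$. This graph is a subalgebra, so the coboundary of $f_k$ is $O(|f_k|^2)$.
The coboundary operator is injective on $C$, hence $f_k=0$ for $k$ large.
\end{proof}

\subsection{Zeros of equivariant maps}

Let a finite group $E$ act freely on a manifold $V$, and let $W$ be a real representation of $E$.
We denote by
$$
e(W)\in H^{\dim W}(V/E,\Z/2)
$$
the top Stiefel--Whitney class of the vector bundle $(V\times W)/E$. It is natural for equivariant maps and multiplicative for
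direct sums.

\begin{Lemma}
\label{Lemma:zeros}
Assume that $V$ and the action are real analytic and that $e(W)\neq0$. The zero set of any analytic equivariant map
$V\to W$ is non-empty, and it contains a submanifold of dimension at least $\dim V-\dim W$.
\end{Lemma}

\begin{proof}
The map defines a section of $(V\times W)/E$, whose zero set $Z\subset V/E$ is a closed analytic subset.
The class $e(W)$ vanishes on the complement of $Z$, so it comes from
$$
H^{\dim W}(V/E,(V/E)\setminus Z;\Z/2)\cong H^{\mathrm{BM}}_{\dim V-\dim W}(Z,\Z/2),
$$
where $H^{\mathrm{BM}}$ is Borel--Moore homology. This group is therefore nonzero. Since $Z$ is triangulable, it is
non-empty and $\dim Z\geq\dim V-\dim W$. Take a top dimensional stratum of $Z$ and lift it to $V$.
\end{proof}

\section{Deformations with dense image}
\label{Section:deform}

This section proves a statement about equivariant equations, Theorem~\ref{Theorem:deform}, in which no manifold is involved.
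We state it in Subsection~\ref{Section:chain}, construct the slice in Subsection~\ref{Section:slice}, and
complete the proof in Subsection~\ref{Section:tower}.

\subsection{A chain of symmetric subgroups}
\label{Section:chain}

Let $J$ be a diagonal $n\times n$ matrix with entries $\pm1$. We treat two situations at the same time.
\begin{itemize}
\item \emph{Compact case.} Here $J$ is the identity, $G$ is $\SO(n)$ with $n\geq3$ or $\SU(n)$ with $n\geq 2$, and we set $r=1$.
\item \emph{Hyperbolic case.} Here $n\geq4$, the first four entries of $J$ are $1,1,1,-1$, the group $G$ is $\SO_0(J)$, $\SU(J)$ or
$\SL_n(\R)$, and we set $r=4$.
\end{itemize}
For $1\leq i\leq n-r$, let $\theta_i$ be conjugation by the reflection that changes the sign of the
$(r+i)$-th coordinate. If $G$ is orthogonal, set $\ell=n-r$. Otherwise set $\ell=n-r+1$ and
$$
\theta_\ell(A)=J\,(A^{t})^{-1}J ,
$$
which on $\SU(J)$ is complex conjugation. The $\theta_i$ are commuting involutions of $G$, so they define an action of
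$E=(\Z/2)^\ell$ on $G$, on $\fg$, and diagonally on their powers.

Let $G_i$ be the identity component of the subgroup fixed by $\theta_{i+1},\ldots,\theta_\ell$. Thus
$$
G_0\subset G_1\subset\cdots\subset G_\ell=G .
$$
For $i\leq n-r$, $G_i$ is the connected orthogonal group of the first $r+i$ coordinates. In particular $G_0$ is trivial in the
compact case, and $G_0=\SO_0(3,1)$ in the hyperbolic case. Let $\fp_i$ be the $(-1)$-eigenspace of $\theta_i$ in $\fg_i$. We have
direct sums of $E$-modules
\begin{equation}
\label{eqn:sum}
\fg_i=\fg_{i-1}\oplus\fp_i,\qquad \fg=\fg_0\oplus\fp_1\oplus\cdots\oplus\fp_\ell .
\end{equation}
On $\fp_i$, the involution $\theta_i$ acts as $-1$ and $\theta_j$ acts trivially for $j>i$. Hence $E$ acts faithfully on $\fg$.

We call the index $i=1$ of the compact case \emph{exceptional}; there $\fp_1=\mathfrak{so}(2)$.

\begin{Lemma}
\label{Lemma:modules}
If $i$ is not exceptional, then $\fp_i$ is a nontrivial irreducible $\fg_{i-1}$-module and $H^1(\fg_{i-1},\fp_i)=0$.
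In the hyperbolic case all the $\fg_j$ are simple, and $\fg_{i-1}$ is the only nonzero proper subalgebra of $\fg_i$ normalized by $\fg_{i-1}$.
\end{Lemma}

\begin{proof}
The algebra $\fg_{i-1}$ is the orthogonal algebra of a form of rank $k\geq2$. The module $\fp_i$ is either the standard one, $\R^k$, or the
module of traceless symmetric endomorphisms of $\R^k$. Both are nontrivial and irreducible over $\R$. The cohomology vanishes by Whitehead's lemma if $k\geq 3$, and
because a generator of $\mathfrak{so}(2)$ acts invertibly if $k=2$.

In the hyperbolic case $k\geq4$, with signature $(3,1)$ if $k=4$, so the algebras are simple. The irreducible modules $\fg_{i-1}$ and $\fp_i$
have different dimensions. Thus they are the only nonzero proper submodules of $\fg_i$, and $\fp_i$ is not a subalgebra because
$0\neq[\fp_i,\fp_i]\subset\fg_{i-1}$.
\end{proof}

\begin{Theorem}
\label{Theorem:deform}
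Let $2\leq d\leq m$ and let $\rho\in G_0^m$. In the hyperbolic case, assume that $\rho$ generates a Zariski dense subgroup of $G_0$.
Let
$$
\Phi\colon U\to\fg^{m-d}
$$
be an analytic $E$-equivariant map on an invariant neighborhood $U$ of $\rho$ in $G^m$, with $\Phi(\rho)=0$. Assume that its
component $\Phi_0\colon U\to\fg_0^{m-d}$ in \eqref{eqn:sum} is a submersion at $\rho$.

Then $\Phi^{-1}(0)$ contains a manifold of dimension at least $d\dim G$, all of whose points generate subgroups of $G$ that are dense in the compact case,
and Zariski dense in the hyperbolic case.
\end{Theorem}

In the compact case the hypothesis on $\Phi_0$ is empty. In both cases nothing is assumed on the differential of the other components, and $U$ may be
taken as small as we wish. Zariski closures are always taken over $\R$.

\subsection{A slice transverse to the smaller group}
\label{Section:slice}

We attach to each $g=(g_1,\ldots,g_m)\in U$ a subalgebra $\fl(g)\subset\fg$ normalized by the $g_j$, after shrinking $U$ as follows.
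\begin{itemize}
\item In the compact case, take $U\subset\Omega^m$ so small that $\Ad(g_j)x=x$ implies $[\log g_j,x]=0$. Let $\fl(g)$ be the subalgebra generated by
the $\log g_j$.
\item In the hyperbolic case, some word in $\rho$ is loxodromic. Take $U$ so small that this word has an eigenvalue of modulus greater than one at
every point of $U$. Let $\fl(g)$ be the Lie algebra of the Zariski closure of the group generated by $g$. This group is infinite, so $\fl(g)\neq0$.
\end{itemize}
In both cases $\fl(g)\subset\fg_i$ when $g\in G_i^m$.

\begin{Definition}
A tuple $g\in U\cap G_i^m$ is \emph{full in $G_i$} if $\fl(g)=\fg_i$.
\end{Definition}

By Theorem~\ref{Theorem:Kuranishi}, our task is to find zeros of $\Phi$ that are full in $G$.

\begin{Lemma}
\label{Lemma:full}
\begin{enumerate}[(i)]
\item The tuples that are full in $G$ form an open subset of $U$, on which $E$ acts freely.
\item Let $i$ be non-exceptional and let $h$ be full in $G_{i-1}$. Then $h$ fixes no nonzero vector of $\fp_i$. If $g_k\to h$ is a sequence in $U\cap G_i^m$ and no $g_k$
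is full in $G_i$, then a subsequence of $\fl(g_k)$ converges to $\fg_{i-1}$.
\end{enumerate}
\end{Lemma}

\begin{proof}
(i) In the compact case, generating $\fg$ is an open condition. In the hyperbolic case, suppose that a full tuple is a limit of tuples $g_k$ that are not full.
A limit of the $\fl(g_k)$ is then a nonzero proper subspace invariant under a Zariski dense subgroup, which is impossible as $\fg$ is simple.
An element of $E$ that fixes a full tuple acts trivially on $\fg$, so it is trivial.

(ii) A vector fixed by $h$ is annihilated by $\fg_{i-1}$, and $\fp_i$ has no such vector other than zero. After passing to a subsequence, $\fl(g_k)$ converges to a proper
subalgebra $\fl$ of $\fg_i$. In the compact case $\fl$ contains the logarithms of the entries of $h$, hence it contains $\fg_{i-1}$, and equality follows from the
irreducibility of $\fp_i$. In the hyperbolic case $\fl$ is nonzero and normalized by $h$, hence by $\fg_{i-1}$, and we apply Lemma~\ref{Lemma:modules}.
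\end{proof}

Shrinking $U$ once more, we may assume that $\Phi_0$ is a submersion on $U$. Then
$$
S=\Phi_0^{-1}(0)
$$
is an $E$-invariant analytic submanifold. Choose an $E$-invariant Riemannian metric on $S$, with exponential map $\Exp$, and an $E$-invariant inner product on $\fg$.
Tangent vectors to $G^m$ are identified with elements of $\fg^m$ by right translation.

Let $i$ be non-exceptional, and let $h\in G_{i-1}^m$ have no nonzero fixed vector in $\fp_i$. Define
\begin{equation}
\label{eqn:N}
N_i(h)=\big\{(p-\Ad(h_1)p,\ldots,p-\Ad(h_m)p)\mid p\in\fp_i\big\}^\perp\subset\fp_i^m .
\end{equation}
These are the directions that leave $G_{i-1}^m$ and are not accounted for by conjugation. They form an $E$-equivariant vector bundle of rank
$(m-1)\dim\fp_i$ over an open subset of $G_{i-1}^m$. For the exceptional index we set $N_1(\rho)=\fp_1^m$, of rank $m$.

If $h\in S$, then $N_i(h)\subset T_hS$. Indeed, $\theta_i$ fixes $h$ and acts trivially on $\fg_0$, so the differential of $\Phi_0$ at $h$ vanishes on the
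$(-1)$-eigenspace of $\theta_i$.

\begin{Proposition}
\label{Proposition:slice}
Let $X\subset S\cap G_{i-1}^m$ be a compact set of tuples that are full in $G_{i-1}$. There exists $\varepsilon>0$ such that, for every $h\in X$ and every
$\eta\in N_i(h)$ with $0<|\eta|\leq\varepsilon$, the tuple $\Exp_h(\eta)$ belongs to $S\cap G_i^m$ and is full in $G_i$.
\end{Proposition}

\begin{proof}
Both $h$ and $\eta$ are fixed by $\theta_j$ for $j>i$. The geodesic they define is fixed too, so it stays in $G_i^m$. For the exceptional index there is nothing else to
prove, as every small nontrivial tuple in $\SO(2)$ is full.

Let $i$ be non-exceptional, and suppose that the statement fails. Then there are $h_k\to h$ in $X$ and nonzero vectors $\eta_k\in N_i(h_k)$, with $\eta_k\to0$,
such that $g_k=\Exp_{h_k}(\eta_k)$ is not full in $G_i$. Consider the map
$$
\Psi(p,h',\eta)=\big(e^{p}\,e^{\eta_j}\,h'_j\,e^{-p}\big)_{j=1,\ldots,m}\in G_i^m ,
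$$
where $p\in\fp_i$, the tuple $h'\in G_{i-1}^m$ is close to $h$, and $\eta\in N_i(h')$ has entries $\eta_j$.
By \eqref{eqn:sum} and \eqref{eqn:N}, its differential at $(0,h,0)$ is an isomorphism. So $(p,h',\eta)$ are local coordinates on $G_i^m$ near $h$. Let $\nu$ denote the third
coordinate, viewed as a smooth function with values in $\fp_i^m$. As $\Exp_{h'}(\eta)$ and $\Psi(0,h',\eta)$ agree to first order in $\eta$,
\begin{equation}
\label{eqn:nu}
\nu(g_k)=\eta_k+O(|\eta_k|^2)\neq0\qquad\text{for $k$ large}.
\end{equation}

On the other hand, by Lemmas~\ref{Lemma:full}, \ref{Lemma:modules} and~\ref{Lemma:rigid}, along a subsequence we have
$\fl(g_k)=\Ad(e^{p_k})\fg_{i-1}$, with $p_k\in\fp_i$ and $p_k\to0$. The entries of the tuple $h'_k=e^{-p_k}g_ke^{p_k}$ normalize $\fg_{i-1}$, and $h'_k\to h$.
Since $\fp_i$ has no invariant vectors, the normalizer of $\fg_{i-1}$ in $G_i$ has Lie algebra $\fg_{i-1}$, and $G_{i-1}$ is open in it. Therefore $h'_k\in G_{i-1}^m$ for $k$ large.
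This means that $g_k=\Psi(p_k,h'_k,0)$, so $\nu(g_k)=0$, in contradiction with \eqref{eqn:nu}.
\end{proof}

\subsection{Proof of Theorem~\ref{Theorem:deform}}
\label{Section:tower}

We apply the slice once for each step of the chain, and then compute an Euler class.

\begin{proof}[Proof of Theorem~\ref{Theorem:deform}]
We construct closed manifolds $X_i$ with an action of $E$, and equivariant maps $f_i\colon X_i\to S\cap G_i^m$ whose values are full in $G_i$.
Let $X_0$ be a point, mapped to $\rho$. Given $f_{i-1}$, let $X_i$ be the unit sphere bundle of $f_{i-1}^*N_i$, and set
$$
f_i(x,\eta)=\Exp_{f_{i-1}(x)}(\varepsilon_i\eta),
$$
where $\varepsilon_i$ is provided by Proposition~\ref{Proposition:slice} for the compact set $f_{i-1}(X_{i-1})$.

The involutions $\theta_j$ with $j>i$ act trivially on $X_i$, and $\theta_i$ acts as the antipodal map on each fiber of $X_i\to X_{i-1}$.
By induction, $\langle\theta_1,\ldots,\theta_i\rangle$ acts freely on $X_i$. The quotient $P_i$ is the projectivization of a vector bundle over $P_{i-1}$, of rank
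$$
n_i\geq(m-1)\dim\fp_i .
$$
Let $t_i\in H^1(P_i,\Z/2)$ be the class of the character that is nontrivial on $\theta_i$ and trivial on the other generators. It restricts to the generator of the cohomology
of each fiber. By the Leray--Hirsch theorem, $H^*(P_i,\Z/2)$ is a free module over $H^*(P_{i-1},\Z/2)$, with basis
\begin{equation}
\label{eqn:basis}
1,\ t_i,\ \ldots,\ t_i^{\,n_i-1}.
\end{equation}

Set $W_i=\fp_i^{m-d}$ and $w_i=\dim W_i$. This module is a sum of characters that are nontrivial on $\theta_i$ and trivial on $\theta_j$ for $j>i$.
So $e(W_i)$ is a product of $w_i$ factors, each of them equal to $t_i$ plus a combination of $t_1,\ldots,t_{i-1}$. In other words, it is a monic polynomial of degree $w_i$
in $t_i$, with coefficients in $H^*(P_{i-1},\Z/2)$. Since $d\geq2$,
$$
w_i=(m-d)\dim\fp_i<n_i .
$$
Hence, in the basis \eqref{eqn:basis}, the coefficient of $t_i^{w_i}$ in $e(W_1)\cdots e(W_i)$ is $e(W_1)\cdots e(W_{i-1})$.
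By induction we conclude that, for $W=W_1\oplus\cdots\oplus W_\ell$,
$$
e(W)\neq0\quad\text{in } H^*(P_\ell,\Z/2).
$$

Let $V\subset S$ be the set of tuples that are full in $G$. By Lemma~\ref{Lemma:full} it is open in $S$ and $E$ acts freely on it. The map $f_\ell\colon X_\ell\to V$ is
equivariant, so $e(W)$ is also nonzero on $V/E$. The restriction of $\Phi$ to $V$ takes values in $W$, because $\Phi_0$ vanishes on $S$. By Lemma~\ref{Lemma:zeros}, its zero set contains a
manifold of dimension at least
$$
\dim S-\dim W=m\dim G-(m-d)\dim\fg_0-(m-d)(\dim\fg-\dim\fg_0)=d\dim G .\qedhere
$$
\end{proof}

\section{Closed 4-manifolds}
\label{Section:4mfd}

Let $M$ be a closed, connected and oriented topological 4-manifold. We choose the orientation so that $b^+\geq b^-$, and we write
$$
d=d(M)=b_1-b^- .
$$
By \cite{West}, $M$ is homotopy equivalent to a finite simplicial complex $K$. Fix a simplicial 4-cycle $z$ of $K$ that represents the fundamental class.
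We keep the notation of Subsection~\ref{Section:cochains}.

\subsection{The Chern--Weil identity for cochains}

A \emph{form} on $K$ is a family of smooth forms on its closed simplices, compatible under restriction to faces. Let $t_i$ now denote the barycentric coordinate of the vertex $i$.
The Whitney form of a $k$-cochain $c$ is
$$
\omega(c)=k!\sum_{i_0<\cdots<i_k}c_{i_0\cdots i_k}\sum_{s=0}^k(-1)^s\,t_{i_s}\,dt_{i_0}\wedge\cdots\wedge\widehat{dt_{i_s}}\wedge\cdots\wedge dt_{i_k}.
$$
It satisfies $d\omega(c)=\omega(\delta c)$, and in cohomology $\omega$ is the inverse of the de Rham isomorphism, which preserves products \cite{Whitney,Dupont}.
So the quadratic form
$$
q(c)=\int_z\omega(c)\wedge\omega(c),\qquad c\in C^2(K,\R),
$$
restricts on cocycles to the intersection form of $M$.

In this subsection $\fg=\mathfrak u(N)$, with the inner product $\langle x,y\rangle=-\operatorname{tr}(xy)$. We extend $q$ to
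$C^2(K,\fg)=C^2(K,\R)\otimes\fg$ by tensoring with this inner product.

\begin{Proposition}
\label{Proposition:CW}
There is a constant $C$ such that, for every sufficiently small $a\in C^1(K,\fg)$, the curvature $F=F(a)$ satisfies:
\begin{enumerate}[(i)]
\item $|\delta F|\leq C\,|a|\,|F|$;
\item $|q(F)|\leq C\,|a|\,|F|^2$.
\end{enumerate}
\end{Proposition}

These inequalities replace the Bianchi identity and the vanishing of the second Chern number. What matters is that the errors are bounded in terms of $F$, and not
only in terms of $a$. This comes from the following lemma.

\begin{Lemma}
\label{Lemma:division}
Let $\Delta$ be a simplex and let $\varphi$ be a smooth vector valued function defined near the origin of $C^1(\Delta,\fg)$. Assume that $\varphi(a)=0$ whenever $F(a)=0$, and that the differential of
$\varphi$ vanishes at the origin. Then $|\varphi(a)|\leq C|a||F(a)|$ for $a$ small. The constant is uniform if $\varphi$ depends smoothly on a point of $\Delta$.
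\end{Lemma}

\begin{proof}
Label the first vertex of $\Delta$ by $0$. Since $F(a)_{0jk}=a_{0j}+a_{jk}-a_{0k}+O(|a|^2)$, the functions
$$
u=(a_{0j})_{0<j},\qquad v=(F(a)_{0jk})_{0<j<k}
$$
are local coordinates at the origin. If $v=0$, then $g_{jk}=g_{0j}^{-1}g_{0k}$ for all $j$ and $k$, so $F(a)=0$. Thus $\varphi(u,0)=0$, and
$$
\varphi(u,v)=\int_0^1\partial_v\varphi(u,sv)\,v\,ds .
$$
To conclude, note that $\partial_v\varphi=O(|u|+|v|)$, because the differential vanishes at the origin.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Proposition:CW}]
For (i), apply Lemma~\ref{Lemma:division} on each 3-simplex to $\varphi(a)=\delta F(a)$, whose differential at the origin is $\delta\circ\delta=0$.

For (ii) we interpolate $a$ by a connection. On a simplex $\Delta$, and for each vertex $i$ of $\Delta$, let $h_i\colon\Delta\to\mathrm U(N)$ be the unitary factor in the polar
decomposition of
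$$
\sum_{j\in\Delta}t_j\,g_{ij} .
$$
This matrix is close to the identity, so $h_i$ is smooth in $a$ and in the point of $\Delta$. Define
$$
A=\sum_{i\in\Delta}t_i\,h_i^{-1}dh_i,\qquad R=dA+A\wedge A .
$$
These expressions are compatible with restriction to a face, because $t_i$ vanishes on the faces that do not contain $i$. So they are $\fg$-valued forms on $K$.
They have the following two properties.

First, suppose that $F(a)$ vanishes on $\Delta$. Then $g_{ij}=g_{i0}g_{0j}$, where $0$ is a vertex of $\Delta$, and so $h_i=g_{i0}h_0$. Hence $A=h_0^{-1}dh_0$ and $R=0$ on $\Delta$.

Second, $h_i=1+\sum_jt_ja_{ij}+O(|a|^2)$, because the $a_{ij}$ are skew-Hermitian. Thus the linear term of $A$ in $a$ is
$$
\sum_{i,j}a_{ij}\,t_i\,dt_j=\omega(a),
$$
and the linear term of $R$ is $\omega(\delta a)$, which is also the linear term of $\omega(F(a))$.

We may therefore apply Lemma~\ref{Lemma:division} to $\varphi(a)=R-\omega(F(a))$ on each simplex. We get, uniformly on $K$,
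\begin{equation}
\label{eqn:R}
R=\omega(F)+O(|a|\,|F|).
\end{equation}
The form $\operatorname{tr}(R\wedge R)$ is the differential of the Chern--Simons form
$\operatorname{tr}(A\wedge dA+\frac23A\wedge A\wedge A)$, which is a form on $K$. As $z$ is a cycle, Stokes' theorem yields
$\int_z\operatorname{tr}(R\wedge R)=0$. Substituting \eqref{eqn:R} in this equality proves (ii).
\end{proof}

\subsection{Reducing the number of equations}

Choose spaces of real 2-cocycles $\mathcal H^+$ and $\mathcal H^-$ that map isomorphically to a maximal positive definite and a maximal negative definite subspace of
$H^2(K,\R)$. Let $\mathcal D$ be a complement to the space of cocycles. Then
$$
C^2(K,\R)=B^2\oplus\mathcal H^-\oplus\mathcal H^+\oplus\mathcal D .
$$
Let $L$ be the projection onto $B^2\oplus\mathcal H^-$. By \eqref{eqn:exact}, this space has dimension $m-b_1+b^-=m-d$.
For any Lie algebra $\fg$ we obtain an analytic map, defined near the origin,
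\begin{equation}
\label{eqn:Phi}
\Phi=(L\otimes\mathrm{Id}_{\fg})\circ F\colon\ \fg^m\to(B^2\oplus\mathcal H^-)\otimes\fg\cong\fg^{m-d}.
\end{equation}
It commutes with all automorphisms of $\fg$.

\begin{Proposition}
\label{Proposition:half}
Let $G$ be compact. For $a\in\fg^m$ sufficiently small, $\Phi(a)=0$ if and only if $F(a)=0$. Thus, near the trivial representation,
$\hom(\pi_1(M),G)$ is the zero set of $\Phi$.
\end{Proposition}

\begin{proof}
By embedding $G$ in a unitary group, we may assume that $\fg=\mathfrak u(N)$. Suppose that $\Phi(a)=0$. Then $F=F(a)$ decomposes as
$$
F=F^++F',\qquad F^+\in\mathcal H^+\otimes\fg,\quad F'\in\mathcal D\otimes\fg .
$$
The operator $\delta$ is injective on $\mathcal D$ and $\delta F'=\delta F$. So Proposition~\ref{Proposition:CW}(i) gives $|F'|=O(|a||F|)$, and therefore
$q(F^+)=q(F)+O(|a||F|^2)$. By Proposition~\ref{Proposition:CW}(ii), $q(F^+)=O(|a||F|^2)$.
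Since $q$ is positive definite on $\mathcal H^+\otimes\fg$, we deduce that $|F^+|^2=O(|a||F|^2)$. Adding both estimates,
$$
|F|^2\leq C'\,|a|\,|F|^2
$$
for a constant $C'$ independent of $a$. Hence $F=0$ when $|a|<1/C'$. The converse is clear.
\end{proof}

\begin{Remark}
Poincar\'e duality plays no role in this proof. It applies to any finite connected complex $K$ with a class in $H_4(K,\R)$, taking for $\mathcal H^-$ any complement of a maximal positive
definite subspace, and $d=b_1(K)-b_2(K)+b^+$. In particular Theorems~\ref{Theorem:dense} and~\ref{Theorem:dimension} hold for finite oriented Poincar\'e complexes of dimension four.
\end{Remark}

\subsection{Proof of Theorems~\ref{Theorem:dense} and~\ref{Theorem:dimension}}

\begin{proof}[Proof of Theorem~\ref{Theorem:dense}]
We have $2\leq d\leq b_1\leq m$. Using logarithms as coordinates, view the map \eqref{eqn:Phi} as defined on a small $E$-invariant neighborhood of the identity in $G^m$.
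It satisfies the hypotheses of Theorem~\ref{Theorem:deform} in the compact case. By Proposition~\ref{Proposition:half}, the zeros provided by that theorem are representations of $\pi_1(M)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Theorem:dimension}]
Fix a maximal torus of the adjoint group of $G$, with Lie algebra $\mathfrak t$. Let $E\subset\operatorname{Aut}(\fg)$ be generated by the elements of order two of this torus
and by a Chevalley involution, which acts as $-1$ on $\mathfrak t$. Then $E\cong(\Z/2)^s$ for some $s$. Each root belongs to a basis of the character lattice of the
torus, so it is nontrivial on some element of order two. It follows that $E$ fixes no nonzero vector of $\fg$.

Let $D\subset\fg^m$ be a small invariant open ball around the origin. Let $E$ act on $(S^k)^s$ by the antipodal maps of the factors, with $k\geq(m-d)\dim G$. The action on
$V=D\times(S^k)^s$ is free, and
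$$
H^*(V/E,\Z/2)=(\Z/2)[x_1,\ldots,x_s]/(x_1^{k+1},\ldots,x_s^{k+1}).
$$
The class $e(\fg^{m-d})$ is a product of $(m-d)\dim G$ nonzero linear forms, so it does not vanish. Apply Lemma~\ref{Lemma:zeros} to the composition of $\Phi$ with the projection $V\to D$.
Its zero set is $(\Phi^{-1}(0)\cap D)\times(S^k)^s$, hence
$$
\dim(\Phi^{-1}(0)\cap D)\geq m\dim G-(m-d)\dim G=d\dim G .
$$
As $D$ is arbitrarily small, the theorem follows from Proposition~\ref{Proposition:half} and the equality $\chi(M)-|\sigma(M)|=2-2d$.
\end{proof}

\subsection{Definite manifolds}

When $b^-=0$ the equations that remain are transverse, and compactness of $G$ is no longer needed.

\begin{Corollary}
\label{Corollary:definite}
Assume that the intersection form of $M$ is definite. Let $\gamma_1,\ldots,\gamma_b\in\pi_1(M)$ represent a basis of $H_1(M,\R)$, and let $G$ be any Lie group.
\begin{enumerate}[(i)]
\item Near the trivial representation $\hom(\pi_1(M),G)$ is a manifold, and evaluation on the $\gamma_j$ is a local diffeomorphism to $G^b$.
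\item If $b\geq2$ and $G$ is connected and semisimple, then $\pi_1(M)$ has representations with dense image in $G$.
\item The homomorphism from the free group on $\gamma_1,\ldots,\gamma_b$ to $\pi_1(M)$ induces an isomorphism of Malcev completions.
\end{enumerate}
\end{Corollary}

\begin{proof}
(i) Here $\mathcal H^-=0$. By \eqref{eqn:exact}, $\Phi$ is a submersion at the origin for every $\fg$. Its zero set $Z(\fg)$ is a manifold with tangent space $H^1(M,\R)\otimes\fg$.
The complex manifold $Z(\mathfrak{gl}_N(\C))$ contains $Z(\mathfrak u(N))$ as a totally real submanifold of half its real dimension. The holomorphic map $F$ vanishes on the latter by
Proposition~\ref{Proposition:half}, so it vanishes on the former near the origin. By Ado's theorem any $\fg$ embeds in some $\mathfrak{gl}_N(\C)$, hence $F$ vanishes on $Z(\fg)$ near the origin.
Finally, the differential of the evaluation map is the isomorphism $H^1(M,\R)\otimes\fg\to\fg^b$.

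(ii) A semisimple Lie algebra is generated by two elements \cite{Kuranishi}, which can be taken small. Apply (i) and Theorem~\ref{Theorem:Kuranishi}.

(iii) The map of Malcev completions is surjective, because it is so on abelianizations. Let $G$ be the simply connected free nilpotent Lie group of class $c$ on
generators $x_1,\ldots,x_b$. By (i), for $\varepsilon>0$ small there is a representation of $\pi_1(M)$ that maps $\gamma_j$ to $\exp(\varepsilon x_j)$. This proves injectivity on the quotients of class $c$, for every $c$.
\end{proof}

\subsection{Examples}

\begin{Example}
\label{Example:optimal}
Let $\chi\equiv\sigma \pmod 2$. If $\chi\geq|\sigma|$, the pair $(\chi,\sigma)$ is realized by a connected sum of $S^1\times S^3$ with copies of $\mathbb{CP}^2$ and
$\overline{\mathbb{CP}}{}^2$. Its fundamental group is cyclic, so it has no dense representation in a semisimple group.
If $\chi<|\sigma|$, set $d=1+(|\sigma|-\chi)/2$. The pair is realized by the connected sum of $d$ copies of $S^1\times S^3$ and $|\sigma|$ copies of $\mathbb{CP}^2$, suitably oriented.
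Its variety of representations is $G^d$.
\end{Example}

\begin{Example}
For the product of $S^2$ with a surface of genus $g\geq2$ we have $d=2g-1$. The bound equals the dimension of the variety of representations of the surface group.
\end{Example}

\begin{Example}
The connected sum of $k\geq2$ four-dimensional tori has $d=k$. Its fundamental group is the free product of $k$ copies of $\Z^4$, with $b_1=4k$, $b_2=6k$ and deficiency $-2k$.
Proposition~\ref{Proposition:half} replaces the $6k$ commutation relations by $3k$ equations. Surgery on a loop lowers $d$ by one, so Theorem~\ref{Theorem:dense} still applies after adding any $k-2$ relations to this group.
\end{Example}

\section{Deformations of Kleinian groups}
\label{Section:Kleinian}

Let $\Gamma<\SO_0(3,1)\cong\mathrm{PSL}_2(\C)$ be as in Theorem~\ref{Theorem:Kleinian}, and let $\rho_0$ denote the inclusion.
Adding its conformal boundary to $\mathbb H^3/\Gamma$ we get a compact aspherical 3-manifold $Y$. The boundary is a non-empty union of closed hyperbolic surfaces, so
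$\chi(\Gamma)=\chi(\partial Y)/2<0$. The manifold $Y$ has the homotopy type of a finite 2-complex with one vertex, which gives a presentation
$$
\Gamma=\langle\gamma_1,\ldots,\gamma_m\mid r_1,\ldots,r_{m-d}\rangle,\qquad d=1-\chi(\Gamma)\geq2 .
$$

\subsection{The initial representation}

Theorem~\ref{Theorem:deform} requires a Zariski dense representation in $\SO_0(3,1)$ at which the relations are transverse. We find one close to $\rho_0$, which may be Fuchsian.

\begin{Lemma}
\label{Lemma:initial}
Every neighborhood of $\rho_0$ in $\hom(\Gamma,\SO_0(3,1))$ contains a Zariski dense representation $\rho$ at which the map
$$
(r_1,\ldots,r_{m-d})\colon\SO_0(3,1)^m\to\SO_0(3,1)^{m-d}
$$
is a submersion.
\end{Lemma}

\begin{proof}
As $\partial Y$ contains no torus, $H^1(Y,\mathfrak{sl}_2(\C))$ has complex dimension $-3\chi(Y)$ at $\rho_0$ \cite[Section~8.8]{KapovichBook}. We also have $H^0(Y,\mathfrak{sl}_2(\C))=0$, because $\Gamma$ is not elementary.
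The twisted Euler characteristic is $3\chi(Y)$, hence $H^2(Y,\mathfrak{sl}_2(\C))=0$. This group is the cokernel of the differential of $(r_1,\ldots,r_{m-d})$. So this map is a submersion at $\rho_0$ and at all nearby points.

Near $\rho_0$ the variety of representations is thus a complex manifold of dimension $3d>3$, and it is not contained in a conjugacy class. Irreducible representations are determined up to conjugacy and finite ambiguity by the squares of their traces.
Hence for some $\gamma\in\Gamma$ the holomorphic function $\rho\mapsto\operatorname{tr}^2\rho(\gamma)$ is not constant near $\rho_0$. Choose $\rho$ close to $\rho_0$ where its value is not real.
Then $\rho(\Gamma)$ preserves no totally geodesic plane. It is not elementary either, since this is an open condition. A subgroup of $\SO_0(3,1)$ with these two properties is Zariski dense, by the classification of
connected subgroups \cite{ChenGreenberg}.
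\end{proof}

\subsection{Proof of Theorem~\ref{Theorem:Kleinian}}

\begin{proof}[Proof of Theorem~\ref{Theorem:Kleinian}]
Take $J$ of signature $(p,q)$, as in the hyperbolic case of Subsection~\ref{Section:chain}. Viewed in $\SL_{p+q}(\C)$, the representation $\rho_0$ is projective Anosov. This property is open, and for a torsion-free group it implies that the
representation is discrete and faithful. When $G$ has real rank one, $\rho_0$ is convex cocompact in $G$, which is also an open property. See \cite{GW} for these facts.
So it suffices to find the required Zariski dense representations in an arbitrary open neighborhood of $\rho_0$.

Choose $\rho$ in this neighborhood as in Lemma~\ref{Lemma:initial}, and view it as a point of $G_0^m$. On a small $E$-invariant neighborhood of $\rho$ in $G^m$, define
$$
\Phi(g)=\big(\log r_1(g),\ldots,\log r_{m-d}(g)\big)\in\fg^{m-d}.
$$
This map is analytic, and it is $E$-equivariant because $E$ acts by automorphisms. Its zeros are representations of $\Gamma$. Its component $\Phi_0$ is a submersion at $\rho$, since by Lemma~\ref{Lemma:initial}
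its restriction to $G_0^m$ already is. Theorem~\ref{Theorem:deform} provides a manifold of Zariski dense representations, of dimension at least $d\dim G=(1-\chi(\Gamma))\dim G$.
\end{proof}

\begin{Example}
Take a compact orientable hyperbolic 3-manifold with two totally geodesic boundary components, and double it along one of them. Bending along the surface of doubling \cite{JohnsonMillson} defines a nonzero class in
$H^1(\Gamma,\mathfrak{sl}_4(\R))$ that vanishes on the boundary. So the double is not infinitesimally rigid relative to its boundary, and the descriptions that assume this property do not apply to it. Theorem~\ref{Theorem:Kleinian} shows that its
holonomy is a limit of Zariski dense representations in $\SL_4(\R)$, in families of dimension at least $15(1-\chi(\Gamma))$.
\end{Example}

\end{document}
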